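\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{parskip,amsmath,amssymb,amsthm,bm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{hyperparameters}[theorem]{Hyperparameters}
\newtheorem{algo}[theorem]{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}

\title{Agnostic Learning of Intersections of Halfspaces\\in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

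\begin{document}
\maketitle

\begin{abstract}
\noindent We study the problem of learning an intersection of $k$ halfspaces in $n$ dimensions from Gaussian examples with arbitrary labels. Our main result is an algorithm with error $(1+\mu)\OPT+\eps$ and running time $n^{\poly(\log(k/\eps),\,1/\mu)}$, where $\OPT$ is the error of the best such intersection. Earlier algorithms with error $O(\OPT)+\eps$ have an exponent polynomial in $1/\eps$ or are designed for constant $k$. By known lower bounds, statistical query algorithms need an exponent that grows with both $\log k$ and $1/\mu$. The result extends to every unknown distribution whose density is at most $M$ times the Gaussian density, with $\log M$ added to the exponent's arguments.

One step resembles an idea of Zhou for regression with self-selection: after restricting the covariates to a suitable rare event, their Hermite moments of logarithmic order point to the hidden vectors. Our event is that the current hypothesis makes a mistake. If mistakes accumulate near a facet, their Hermite moments give a rough estimate of its normal, and we restrict further along that estimate. A geometric theorem bounds the number of restrictions. It says that the constraints close to a typical point of a polyhedron lie, at every scale, near one subspace of polylogarithmic dimension.
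\end{abstract}

\tableofcontents

\section{Introduction}

Baum~\cite{Bau90} studied rules that accept a point only if it passes each of several linear tests. A lender, for example, may approve an application when each of $k$ linear scores clears its threshold. Someone who wants to reconstruct the rule from past applications and recorded decisions meets two obstacles:
\begin{enumerate}[(1)]
\item A rejection does not say which test failed, so the data cannot be split into $k$ problems about single halfspaces.
\item Some records are wrong. A typical test may be responsible for only a $1/k$ fraction of the decisions, so even a small error rate can erase some tests and blur the thresholds of all the others.
\end{enumerate}

\paragraph{Agnostic Learning of Polyhedra.}
The agnostic model~\cite{KSS94} captures the second obstacle by assuming nothing about the labels. The learner is compared with the best intersection of $k$ halfspaces, whose error is denoted by $\OPT$. As is standard for this class, we take the examples to be Gaussian.

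\paragraph{Accuracy and Running Time.}
Klivans, O'Donnell and Servedio~\cite{KOS08} achieve error $\OPT+\eps$ in time $n^{O(\log k/\eps^4)}$. The exponent has since been lowered to $\widetilde O(\log k/\eps^2)$~\cite{PSW26}. For this error guarantee, statistical query (SQ) algorithms need an exponent polynomial in $1/\eps$ even when $k=1$~\cite{DKPZ21}.

For one halfspace, the usual remedy is to allow error $O(\OPT)+\eps$, which can be reached in polynomial time~\cite{ABL17,DKTZ22}. Much less is known for many halfspaces. The error bounds of \cite{DKS18} and \cite{DIKZ25} lose a factor that grows with $k$, and both algorithms take time exponential in $k$. Diakonikolas, Kane and Ma~\cite{DKM26} recently obtained any desired constant factor for $k=O(1)$. To our knowledge, it was open whether a constant factor can be achieved in time quasi-polynomial in $n$, $k$ and $1/\eps$. We show that every factor larger than one can.

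\subsection{Our Contributions}

Let $\gamma$ denote the standard Gaussian measure on $\R^n$, where $n\ge2$.

\begin{definition}[Agnostic Learning of $k$ Halfspaces]\label{def:model}
The learner receives independent samples $(\bm X,Y)$ from an unknown distribution on $\R^n\times\{\pm1\}$. For $h:\R^n\to\{\pm1\}$, let $\err(h)=\Pr[h(\bm X)\ne Y]$. We write $\OPT$ for the infimum of $\err(2\cdot\1_K-1)$ over all sets
\begin{equation}\label{eq:K}
K=\{\bm x: s_j(\bm x)\ge0\text{ for all }j\in[k]\},\qquad s_j(\bm x)=\theta_j-\ip{\bm v_j}{\bm x},\qquad |\bm v_j|=1 .
\end{equation}
\end{definition}

There is no condition on the thresholds, on the angles between the normals, or on the size of $k$ relative to $n$. We can also relax the Gaussian assumption, which is the case $M=1$ below.

\begin{assumption}[Smoothness]\label{ass:smooth}
The law of $\bm X$ has a density $\varrho\le M$ with respect to $\gamma$. The learner knows $M$ but not $\varrho$.
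\end{assumption}

\begin{theorem}[Quasi-Polynomial Approximation Scheme]\label{thm:main}
Let $\mu,\eps\in(0,1/4]$. Under Assumption~\ref{ass:smooth}, a randomized algorithm returns a hypothesis $h$ that satisfies
\[
\err(h)\le(1+\mu)\OPT+\eps
\]
with probability at least $0.99$. Its sample complexity, its running time and the time to evaluate $h$ are all
\[
n^{\poly(\log(kM/\eps),\,1/\mu)} .
\]
\end{theorem}

Since $\OPT\le1/2$, the error is at most $\OPT+\mu/2+\eps$, so lower bounds for additive error apply. In the parameter ranges of those bounds, SQ algorithms have complexity $n^{\Omega(1/\mu^2)}$ when $k=1$ and $\eps=\mu$~\cite{DKPZ21}. They have complexity $n^{\widetilde\Omega(\log k)}$ when $\mu$ and $\eps$ are small constants~\cite{HSSV22}. Thus, already for $M=1$, such algorithms cannot improve the theorem to polynomial time.

The hypothesis $h$ need not be an intersection of halfspaces. We have also not optimized the exponent. The proof gives $O(\log^{37}(kM/(\eps\mu))/\mu^{10})$, which is far from the lower bounds. Running time counts real arithmetic operations, elementary functions and Gaussian draws.

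\subsubsection{Technical Contributions}

Zhou~\cite{Zho26} restricts the covariates of a self-selection model to samples with a large response. He shows that their Hermite moments of logarithmic order reveal the regressors. A rough direction then defines a further restriction, and a signed weight removes what has been learned so that the process can repeat.

Our algorithm has a similar outline, with the mistakes of the current hypothesis in the role of the large responses. Two new arguments are needed. First, arbitrary labels destroy the decomposition of the moments into tensor powers. We replace it by a dichotomy: for each facet, either the moments reveal a rough normal or few mistakes lie near the facet. Second, the facets are not separated, so many of them can matter at one point, each at its own scale. Theorem~\ref{thm:local} shows that one low-dimensional subspace accounts for all these scales.

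\section{Technical Overview}

This section is informal. It takes $M=1$ and ignores sampling error. ``Polylogarithmic'' means polynomial in $\log(k/\eps)$ and $1/\mu$.

\subsection{Prior Techniques}

\paragraph{Polynomial Regression.}
Nazarov~\cite{Naz03} proved that only a $O(\sigma\sqrt{\log k})$ fraction of Gaussian points lie within distance $\sigma$ of the boundary of $K$. So $\1_K$ is close to its smoothing at scale $\sigma$, which is close to a polynomial of degree about $\sigma^{-2}$~\cite{KOS08}. When $\OPT$ is of order $\eps$, one needs $\sigma\le\eps$, and the degree is too large.

\paragraph{Localization.}
For one halfspace, one can estimate the normal roughly and concentrate on a band around the estimate~\cite{ABL17}. Daniely~\cite{Dan15} combined this with polynomial regression to reach error $(1+\mu)\OPT+\eps$ for a homogeneous halfspace on the sphere. With $k$ halfspaces the bands overlap, and it is not clear which band is responsible for a given mistake.

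\subsection{Our Approach}

\subsubsection{Restricting to the Mistakes}
We use the agnostic booster of Kalai and Kanade~\cite{KK09}. In each round it gives every example a signed weight $W$ with the sign of $Y$, and $|W|=1$ on the current mistakes. If the hypothesis is not yet good enough, either a trivial update helps or the best $K$ satisfies
\[
|\E[W\1_K(\bm X)]|>\mu\,\E|W|+\eps .
\]
The advantage $\mu$ is relative to the total weight, which may be as small as $\eps$. It is enough to find a test with quasi-polynomially small correlation with $W$.

\subsubsection{Hermite Moments of the Mistakes}
Smooth the signed weight at a scale $\sigma$ with $1/\sigma$ polylogarithmic. If the result is not negligible, its sign gives a test. Otherwise the advantage of $K$ must come from a thin shell around its boundary, and so the \emph{unsigned} weight $|W|$ accumulates in that shell.

Consider the part of the shell next to facet $j$, and move outward along $\bm v_j$. If the smoothed unsigned weight changes slowly along the way, this part has much less weight than the prism behind it. The prisms of different facets are disjoint, so such facets contribute little in total. For every other facet, the gradient of the smoothed weight at a random point has a noticeable chance of being correlated with $\bm v_j$. We compute this gradient from the Hermite moments $\E[|W|\,h_\alpha(\bm X)]$ of polylogarithmic order.

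\subsubsection{Restricting Along Rough Directions}
Given a subspace $U$ spanned by such gradients, we smooth at scale $\sigma$ in $U^\perp$ and at a much finer scale in $U$. This amounts to restricting the $U$-coordinates to a small cell. Inside the cell only $P_{U^\perp}\bm v_j$ matters, so the shell at facet $j$ is thinner and the same dichotomy applies again. The algorithm does not know which gradients are useful. It tries all of them, which produces a tree of subspaces with quasi-polynomial branching.

\subsubsection{Bounding the Depth}
The tree must have polylogarithmic depth, so no branch can treat all $k$ facets. In the analysis, each point $\bm x$ takes its own random path down the tree and follows only the facets that are close to it. Which facets count as close changes as $U$ grows. We show that for most $\bm x\in K$ all the vectors $\bm v_j/s_j(\bm x)$ lie within polylogarithmic distance of a single subspace $E$ of polylogarithmic dimension. Each step then shrinks a determinant on $E$, so the path is short.

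\subsection{Organization}
Sections~\ref{sec:related} and~\ref{sec:prelim} contain related work and preliminaries. Section~\ref{sec:local} proves the geometric theorem. Section~\ref{sec:explore} builds the tree, and Section~\ref{sec:weak} shows that the tree yields a useful test. Section~\ref{sec:boost} completes the proof of Theorem~\ref{thm:main}.

\section{Related Works}\label{sec:related}

\paragraph{Adversarial Label Noise.}
For Gaussian examples, the algorithm of \cite{DKS18} has error $\poly(k)\OPT^{\Omega(1)}+\eps$ and tolerates corrupted examples as well as corrupted labels. That of \cite{DIKZ25} has error $k\,\widetilde O(\OPT)+\eps$ in time $\poly(n)2^{\poly(k/\eps)}$. Tikhonov and Vasilyan~\cite{TV26} give a proper learner with error $\OPT+\eps$. The result of \cite{DKM26} covers log-concave distributions and arbitrary Boolean functions of a constant number of halfspaces. Our theorem does not cover either generalization.

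\paragraph{Exact or One-Sided Labels.}
Vempala~\cite{Vem10} finds the span of the normals from noiseless Gaussian examples by principal component analysis. The learner of \cite{DIKM26}, for positive and imperfect unlabeled data, has an exponent of $n$ that is logarithmic in $k/\eps$. It uses the fact that positive examples never leave $K$, which fails in our model. Subexponential algorithms for noiseless labels and general distributions appear in \cite{APS26,PV26}, for few halfspaces or under a margin condition.

\paragraph{Borrowed Tools.}
Besides high-order Hermite moments, as in \cite{Zho26}, and the booster of \cite{KK09}, we use the disjoint prisms of \cite{Naz03}. Lemma~\ref{lem:proj} starts from the degrees-of-freedom formula for projections onto polyhedra~\cite{MW00}. Our random paths use the exponential mechanism~\cite{MT07} to make their choices stable, and the determinant argument is the standard elliptical potential. Theorem~\ref{thm:local} can be read as a statement about Macbeath regions, and it plays a role similar to that of a switching lemma.

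\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperparameters}

Let $C_1\ge1$ be the absolute constant in Theorem~\ref{thm:local}, and let $C_0$ be a sufficiently large absolute constant.

\begin{hyperparameters}\label{hyp}
Outside Section~\ref{sec:local}, we fix
\begin{align*}
L&=C_0\log\frac{kM}{\eps\mu}, & \delta&=e^{-L}, & c&=\frac{\mu}{1600L},\\
q&=C_1L^2, & \lambda&=C_1L^8, & R&=\lceil 39qL/c^2\rceil,\\
\ell&=\frac{c}{4\lambda}, & \beta&=\frac{2L}{\ell}, & a&=2R\beta,\\
\tau&=\frac{\mu}{100a}, & \sigma&=\frac{\tau}{4\sqrt L}, & \kappa&=\delta^{R+2}.
\end{align*}
\end{hyperparameters}

Here $c$ is the correlation of a rough direction, $R$ is the depth of the tree, $\tau$ is the width of the shell, and $\sigma$ is the smoothing scale. Direct substitution gives $R=O(L^5/\mu^2)$, $\sigma^{-2}=O(L^{31}/\mu^8)$, and
\begin{equation}\label{eq:params}
a\sigma=4c\sqrt L\le\sqrt L,\qquad \tau\le\ell/2\le1,\qquad 1/\sigma\ge a\ge4RL .
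\end{equation}
For large $C_0$ we also have $kR\delta\le1$ and $k\sqrt L\,\delta\le1$, and $(k+R)\delta$ is smaller than any prescribed constant multiple of $\eps/M$.

\subsection{Notation}

Vectors are bold, $|\cdot|$ is the Euclidean norm, and $P_U$ is the orthogonal projector onto $U$. We write $\phi$ for the density of $\gamma$. Expectations and norms $\|\cdot\|_p$ of functions on $\R^n$ refer to $\gamma$, and $\bm z$ always denotes a standard Gaussian vector. We set $\sign(0)=1$.

\subsection{Properties of Gaussians}

\begin{proposition}[Log-Concavity; \cite{Pre73} and {\cite[Lemmas 5.4, 5.5]{LV07}}]\label{prop:lc}
For convex sets $A,B$ and $t\in[0,1]$, we have $\gamma((1-t)A+tB)\ge\gamma(A)^{1-t}\gamma(B)^t$. A nonconstant affine function $S$ of a vector with a log-concave density has a log-concave density. That density is at most $1/\mathrm{sd}(S)$, and $\Pr[S\le\E S]\ge1/e$.
\end{proposition}

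If moreover $S\ge0$, the last two bounds give
\begin{equation}\label{eq:meansd}
\E S\ge\mathrm{sd}(S)/e .
\end{equation}

\begin{proposition}[Restricted Gaussians]\label{prop:kl}
Suppose $\gamma(Q)\ge e^{-\Lambda}$. Let $\bar{\bm x}$ be the mean of $\gamma$ conditioned on $Q$, and let $\nu_1,\dots,\nu_n$ be the eigenvalues of its covariance. Then
\[
|\bar{\bm x}|^2+\sum_i(\nu_i-1-\log\nu_i)\le2\Lambda,\qquad \E\dist(\bm z,Q)^2\le2\Lambda .
\]
\end{proposition}

\begin{proof}
The conditioned measure has relative entropy at most $\Lambda$ with respect to $\gamma$. Among all laws with a given mean and covariance, the Gaussian minimizes this relative entropy, which gives the first bound. The second follows from Talagrand's inequality $W_2^2(\nu,\gamma)\le2\,\mathrm{KL}(\nu\|\gamma)$~\cite{Tal96}.
\end{proof}

\subsection{Hermite Polynomials and Smoothing}

For a subspace $U$, put
\[
\Theta_U=\sigma P_{U^\perp}+\sigma\delta P_U,\qquad \Gamma_U=(I-\Theta_U^2)^{1/2},\qquad T_Uf(\bm x)=\E_{\bm z}f(\Gamma_U\bm x+\Theta_U\bm z).
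\]
If $\bm x\sim\gamma$ and $\bm x'=\Gamma_U\bm x+\Theta_U\bm z$, we call $(\bm x,\bm x')$ a \emph{$U$-pair}. Its law is symmetric in $\bm x$ and $\bm x'$, so $\E[f(\bm x)g(\bm x')]=\E[g\,T_Uf]$. We write $\nabla^\perp=P_{U^\perp}\nabla$.

Choose orthonormal coordinates in $U$ and in $U^\perp$. The products $h_{\alpha,\alpha'}$ of normalized Hermite polynomials, with multi-index $\alpha$ in $U$ and $\alpha'$ in $U^\perp$, form an orthonormal basis of $L^2(\gamma)$. They satisfy~\cite[Chapter 11]{OD14}
\begin{equation}\label{eq:hermite}
\begin{aligned}
T_Uh_{\alpha,\alpha'}&=(1-\sigma^2\delta^2)^{|\alpha|/2}(1-\sigma^2)^{|\alpha'|/2}h_{\alpha,\alpha'},\\
\|f\|_2^2+\|\nabla^\perp f\|_2^2&=\sum_{\alpha,\alpha'}(1+|\alpha'|)\,\E[fh_{\alpha,\alpha'}]^2 .
\end{aligned}
\end{equation}

\begin{lemma}[Gradient Bounds]\label{lem:grad}
If $0\le f\le1$, then $|\nabla^\perp T_Uf|\le1/\sigma$ and $|\nabla^\perp T_Uf|\le\sqrt{2L}\,(T_Uf+\delta)/\sigma$ everywhere.
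\end{lemma}

\begin{proof}
Let $\bm d\in U^\perp$ be a unit vector and $Z=\ip{\bm d}{\bm z}$. Differentiating the kernel gives
\[
|\partial_{\bm d}T_Uf(\bm x)|\le\sigma^{-1}\E[f(\Gamma_U\bm x+\Theta_U\bm z)\,|Z|].
\]
The expectation is at most $1$. It is also at most $\sqrt{2L}\,T_Uf(\bm x)+\E[|Z|\1\{|Z|>\sqrt{2L}\}]$, and the last term is at most $\delta$.
\end{proof}

\section{Local Structure of Polyhedra}\label{sec:local}

This section is purely geometric. Its main result compares each normal with the slack of its constraint at a typical point.

\begin{theorem}[Local Structure]\label{thm:local}
There is an absolute constant $C_1$ with the following property. Let $K$ be as in \eqref{eq:K} and let $L\ge\log(2k)+1$. There is a set $K^\circ\subseteq K$ with $\gamma(K\setminus K^\circ)\le e^{-L}$ such that every $\bm x\in K^\circ$ has a subspace $E$ satisfying
\[
\dim E\le C_1L^2,\qquad |P_{E^\perp}\bm v_j|\le C_1L^8\,s_j(\bm x)\quad\text{for all }j\in[k].
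\]
\end{theorem}

The proof has three steps. We show that a Gaussian point projects onto a face of small codimension. We deduce that a slightly shrunken copy of a polyhedron keeps half of its measure. We then apply this fact recursively to the part left over.

\subsection{Projections onto a Polyhedron}

Let $Q$ be a nonempty polyhedron given by $N$ inequalities. Let $p(\bm y)$ be the point of $Q$ nearest to $\bm y$, and put $\bm r(\bm y)=\bm y-p(\bm y)$. The point $p(\bm y)$ lies in the relative interior of a unique face. Let $\Pi(\bm y)$ project onto the normal space of that face, and let $m(\bm y)$ be its rank.

The points $\bm y$ that belong to a given face form a convex set. On that set $\bm r$ is affine with linear part $\Pi$, and $\bm r=\Pi\bm r$. The map $\bm r$ is Lipschitz on $\R^n$, and $\nabla|\bm r|^2=2\bm r$.

\begin{lemma}[Small Codimension]\label{lem:proj}
Let $\Lambda\ge\log(3N)$. For $b\ge1$, put $D(b)=\E|\bm r(b\bm z)|^2$ and $\bar m(b)=\E\,m(b\bm z)$. Then
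\[
\E|\Pi(b\bm z)\bm z|^2\le4\Lambda(\bar m(b)+1),\qquad \bar m(b)\le4\Lambda D(b)+1,\qquad D\Bigl(1+\frac1{16\Lambda}\Bigr)\le e\,(D(1)+1).
\]
\end{lemma}

\begin{proof}
A normal space of dimension $m$ is spanned by $m$ of the normals, so there are at most $N^m$ such spaces. A fixed projector $\Pi$ of rank $m$ has $\E e^{|\Pi\bm z|^2/4}=2^{m/2}$. Summing over all possible projectors,
\[
\E\exp\Bigl(\tfrac14|\Pi(b\bm z)\bm z|^2-m(b\bm z)\log(3N)\Bigr)\le\sum_{m\ge0}(\sqrt2/3)^m\le2 .
\]
Jensen's inequality gives the first bound.

Gaussian integration by parts gives $\E\ip{\bm z}{\bm r(b\bm z)}=b\,\bar m(b)$. Since $\bm r=\Pi\bm r$, Cauchy--Schwarz yields
\[
\bar m(b)^2\le D(b)\,\E|\Pi(b\bm z)\bm z|^2\le4\Lambda D(b)(\bar m(b)+1).
\]
This implies the second bound. Finally, for $b\in[1,2]$,
\[
D'(b)=2\,\E\ip{\bm z}{\bm r(b\bm z)}=2b\,\bar m(b)\le16\Lambda(D(b)+1),
\]
and integration gives the third bound.
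\end{proof}

\subsection{Shrinking a Polyhedron}

Let $\bar{\bm x}$ be the mean of $\gamma$ conditioned on $Q$. For $t\in[0,1)$, put $Q_t=\bar{\bm x}+(1-t)(Q-\bar{\bm x})$.

\begin{lemma}[Shrinking]\label{lem:shrink}
There is an absolute constant $C_2$ such that, if $\Lambda\ge\log(3N)$ and $\gamma(Q)\ge e^{-\Lambda}$, then $\gamma(Q_t)\ge\gamma(Q)/2$ for $t=1/(C_2\Lambda^4)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:kl}, $|\bar{\bm x}|^2\le2\Lambda$ and all covariance eigenvalues are at least $e^{-2\Lambda-1}$. Apply \eqref{eq:meansd} to the slack of each inequality. It shows that $Q$ contains the ball of radius $r_0=e^{-\Lambda-2}$ around $\bar{\bm x}$.

\emph{The shrunken polyhedron is close to a Gaussian point.}
Put $b=1+1/(16\Lambda)$ and $t_1=1-1/b$. Then
\[
\dist(\bm z,Q_{t_1})=\frac1b\dist\bigl(b\bm z-(b-1)\bar{\bm x},\,Q\bigr)\le\dist(b\bm z,Q)+|\bar{\bm x}| .
\]
Proposition~\ref{prop:kl} and the third bound of Lemma~\ref{lem:proj} give $\E\dist(\bm z,Q_{t_1})^2=O(\Lambda)$.

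From now on, let $p,\bm r,\Pi,m$ refer to $Q_{t_1}$, which also has $N$ inequalities. Apply the first two bounds of Lemma~\ref{lem:proj} to it with scale $1$. By Markov's inequality, for an absolute constant $C\geq1$, there is a set $A$ with $\gamma(A)\ge1/2$ on which
\[
|\bm r(\bm z)|\le C\Lambda^{1/2},\qquad m(\bm z)\le C\Lambda^2,\qquad |\Pi(\bm z)\bm z|\le C\Lambda^{3/2}.
\]

\emph{A lower bound on the measure.}
Put $\xi=t_1r_0/(2C\Lambda^{1/2})$, so that $\log(1/\xi)=O(\Lambda)$. Define $\Psi(\bm z)=p(\bm z)+\xi\bm r(\bm z)$. The nearest point of $Q_{t_1}$ to $\Psi(\bm z)$ is again $p(\bm z)$, so $\Psi$ is injective. It is piecewise affine with Jacobian $\xi^{m(\bm z)}$. On $A$,
\[
|\Psi(\bm z)|^2=|\bm z-(1-\xi)\bm r|^2\le|\bm z|^2+2|\Pi\bm z|\,|\bm r|+|\bm r|^2\le|\bm z|^2+O(\Lambda^2).
\]
A change of variables therefore gives $\gamma(\Psi(A))\ge\frac12\xi^{C\Lambda^2}e^{-O(\Lambda^2)}=e^{-O(\Lambda^3)}$.

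Every point of $\Psi(A)$ is within distance $t_1r_0/2$ of $Q_{t_1}$. Hence
\[
\Psi(A)\subseteq\bar{\bm x}+(1-t_1)(Q-\bar{\bm x})+\tfrac{t_1}2(Q-\bar{\bm x})=Q_{t_1/2},
\]
and so $\gamma(Q_{t_1/2})\ge e^{-O(\Lambda^3)}$.

\emph{Interpolation.}
By Proposition~\ref{prop:lc}, the function $t\mapsto\log\gamma(Q_t)$ is concave. Since $1/t_1=O(\Lambda)$, we get $\gamma(Q_t)\ge\gamma(Q)e^{-O(\Lambda^4t)}$ for $t\le t_1/2$. The claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

Call a subset of $K$ a \emph{cell} if it is defined by inequalities of the form $\pm\ip{\bm v_j}{\bm x}\le\theta$. At most $2k$ inequalities are needed for any cell. Put $\Lambda=4L^2$, $t=1/(C_2\Lambda^4)$ and $g=\lceil\log_2(2e^L)\rceil\le3L$.

\emph{Recursive decomposition.}
Generation $0$ consists of $K$. We treat each cell $Q$ of generations $0,\dots,g-1$ as follows. If $\gamma(Q)<e^{-\Lambda}$, we discard it. Otherwise we add $Q_t$ to $K^\circ$ and split $Q\setminus Q_t$ according to the first inequality of $Q_t$ that is violated. Up to null sets, this gives at most $2k$ cells of the next generation. By Lemma~\ref{lem:shrink}, their total measure is at most $\gamma(Q)/2$.

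Generation $g$ has total measure at most $2^{-g}\le e^{-L}/2$. The discarded cells have total measure at most $(2k)^ge^{-\Lambda}\le e^{-L}/2$. Thus $\gamma(K\setminus K^\circ)\le e^{-L}$.

\emph{The subspace.}
Let $\bm x\in Q_t$ for a cell $Q$ that was not discarded. Let $\Sigma$ be the covariance of $\gamma$ conditioned on $Q$, and let $E$ be spanned by its eigenvectors with eigenvalue below $1/2$. Each such eigenvalue contributes at least $\log2-1/2$ to the sum in Proposition~\ref{prop:kl}. Hence $\dim E\le11\Lambda$.

Write $\bm x=t\bar{\bm x}+(1-t)\bm x'$ with $\bm x'\in Q$. Every $s_j$ is nonnegative on $Q$, so \eqref{eq:meansd} gives
\[
s_j(\bm x)\ge t\,s_j(\bar{\bm x})\ge\frac te\sqrt{\bm v_j^\top\Sigma\bm v_j}\ge\frac t{e\sqrt2}|P_{E^\perp}\bm v_j| .
\]
Since $1/t=O(L^8)$, this proves the theorem.\qed

\section{Directions from Restricted Hermite Moments}\label{sec:explore}

In this section and the next, we are given samples $(\bm X,W)$, where $\bm X$ satisfies Assumption~\ref{ass:smooth} and $W\in[-1,1]$. Define
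\[
F(\bm x)=\frac{\varrho(\bm x)}M\,\E[W\mid\bm X=\bm x],\qquad G(\bm x)=\frac{\varrho(\bm x)}M\,\E[|W|\mid\bm X=\bm x].
\]
Then $|F|\le G\le1$. Moreover, $\E[F\psi]=\E[W\psi(\bm X)]/M$ and $\E[G\psi]=\E[|W|\psi(\bm X)]/M$. We abbreviate $F_U=T_UF$ and $G_U=T_UG$.

\begin{algo}[\textsc{Explore}]\label{alg:explore}
Put $N=\lceil\kappa^{-2}\rceil$. Start with an empty list $\mathcal H$ and a root at level $0$ labeled by $U=\{\bm0\}$. Process each node of level less than $R$, with label $U$, using fresh randomness:
\begin{enumerate}[1.]
\item Compute polynomial estimates $\widehat F_U$ and $\widehat G_U$ as in Lemma~\ref{lem:est}.
\item Draw $N$ points $\bm x\sim\gamma$. Whenever $\nabla^\perp\widehat G_U(\bm x)\ne\bm0$, normalize it to a unit vector $\bm u\in U^\perp$, and create a child with \emph{direction} $\bm u$ and label $U+\R\bm u$.
\item Draw $N$ vectors $\bm z\sim\gamma$. For each, add the function $\bm x\mapsto\sign\widehat F_U(\Gamma_U\bm x+\Theta_U\bm z)$ to $\mathcal H$.
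\end{enumerate}
Return $\mathcal H$.
\end{algo}

For the analysis, fix a polyhedron $K$ as in \eqref{eq:K}. Put
\[
\|\bm v\|_U=\max\{|P_{U^\perp}\bm v|,\delta\}.
\]
This quantity does not increase when $U$ grows. Call $j$ \emph{open at $U$} if $|P_{U^\perp}\bm v_j|>\delta$. For such $j$, define
\[
\bm d_{U,j}=\frac{P_{U^\perp}\bm v_j}{|P_{U^\perp}\bm v_j|},\qquad B_{U,j}=\bigl\{\bm x:|\partial_{\bm d_{U,j}}G_U(\bm x)|>a\,(G_U(\bm x)+\delta)\bigr\}.
\]

\begin{theorem}[Exploration]\label{thm:explore}
\textsc{Explore} takes $n^{O(RL/\sigma^2)}$ samples and time. With probability at least $1-\kappa^3$, the following statements hold at every processed node, where $U$ is its label.
\begin{enumerate}[(i)]
\item If $j$ is open at $U$ and $\gamma(B_{U,j})\ge\kappa$, then the direction $\bm u$ of some child satisfies $|\ip{\bm u}{\bm d_{U,j}}|\ge c$.
\item If $\|F_U\|_1\ge\kappa$, then some $\psi\in\mathcal H$ satisfies $\E[W\psi(\bm X)]\ge\kappa/4$.
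\end{enumerate}
\end{theorem}

\subsection{Moment Estimation}

\begin{lemma}[Estimating the Smoothed Weights]\label{lem:est}
Let $\dim U<R$ and $f\in\{F,G\}$. With $n^{O(RL/\sigma^2)}$ samples and time, one can compute a polynomial $\widehat f_U$ such that, with probability at least $1-\kappa^{3R+4}$,
\[
\|\widehat f_U-T_Uf\|_2^2+\|\nabla^\perp(\widehat f_U-T_Uf)\|_2^2\le(\delta\kappa)^2 .
\]
\end{lemma}

\begin{proof}
Put $D=\lceil2\sigma^{-2}\log(8/(\sigma\delta\kappa)^2)\rceil=O(RL/\sigma^2)$. Keep the Hermite indices with $|\alpha'|\le D$ and $|\alpha|\le D/\delta^2$. Their number is
\[
N_0\le(n+1)^D(D/\delta^2+1)^R=n^{O(RL/\sigma^2)}.
\]
For each of them, estimate $\E[fh_{\alpha,\alpha'}]$ by averaging $N_1$ samples of $Wh_{\alpha,\alpha'}(\bm X)/M$ or $|W|h_{\alpha,\alpha'}(\bm X)/M$, as appropriate. Each sample has second moment at most $1$, by Assumption~\ref{ass:smooth}. Multiply the estimates by the eigenvalues in \eqref{eq:hermite} to obtain $\widehat f_U$.

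By \eqref{eq:hermite}, the squared error in a coefficient of $f$ enters the total error with the factor
\[
(1+|\alpha'|)(1-\sigma^2)^{|\alpha'|}(1-\sigma^2\delta^2)^{|\alpha|}\le2\sigma^{-2}e^{-\sigma^2|\alpha'|/2-\sigma^2\delta^2|\alpha|}.
\]
Since $\|f\|_2\le1$, the omitted indices contribute at most $(\delta\kappa)^2/4$. The retained ones contribute at most $2\sigma^{-2}N_0/N_1$ in expectation. Take $N_1=\lceil4N_0(\sigma\delta\kappa)^{-2}\kappa^{-3R-4}\rceil$ and apply Markov's inequality. Since $R\le\sigma^{-2}$, we have $N_1=n^{O(RL/\sigma^2)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:explore}}

Fix a processed node, condition on its label, and suppose both estimates satisfy Lemma~\ref{lem:est}.

\emph{Proof of (i).}
By Chebyshev's inequality, the error in $\nabla^\perp\widehat G_U$ exceeds $a\delta/2$ on a set of measure at most $4\kappa^2/a^2\le\kappa/2$. So each point drawn in Step 2 has probability at least $\kappa/2$ of lying in $B_{U,j}$ and outside this set. At such a point, Lemma~\ref{lem:grad} and \eqref{eq:params} give
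\[
|\partial_{\bm d_{U,j}}\widehat G_U|\ge\frac a2(G_U+\delta),\qquad
|\nabla^\perp\widehat G_U|\le\Bigl(\frac{\sqrt{2L}}\sigma+\frac a2\Bigr)(G_U+\delta)\le\frac{2\sqrt L}\sigma(G_U+\delta).
\]
The resulting direction has $|\ip{\bm u}{\bm d_{U,j}}|\ge a\sigma/(4\sqrt L)=c$.

\emph{Proof of (ii).}
Let $\psi_{\bm z}$ be the function built from $\bm z$ in Step 3. Then
\[
\E_{\bm z}\E[F\psi_{\bm z}]=\E[F_U\sign\widehat F_U]\ge\|F_U\|_1-2\delta\kappa\ge\kappa/2 .
\]
Since $\E[F\psi_{\bm z}]\le1$, each draw has $\E[F\psi_{\bm z}]\ge\kappa/4$ with probability at least $\kappa/4$. In that case $\E[W\psi_{\bm z}(\bm X)]\ge\kappa/4$, because $M\ge1$.

\emph{Failure probability and running time.}
A node fails with probability at most $2\kappa^{3R+4}+(k+1)e^{-N\kappa/4}\le3\kappa^{3R+4}$. At most $N^R\le\kappa^{-3R}=e^{O(R^2L)}$ nodes are processed. A union bound and Lemma~\ref{lem:est} complete the proof.\qed

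\section{Weak Learning}\label{sec:weak}

We now show that the tree contains a useful test whenever a polyhedron has an advantage relative to the total weight.

\begin{theorem}[Weak Learning]\label{thm:weak}
Suppose that a polyhedron $K$ as in \eqref{eq:K} satisfies $|\E[W\1_K(\bm X)]|>\mu\,\E|W|+\eps$. With probability at least $1-\kappa^3$, the list returned by \textsc{Explore} contains a function $\psi$ with $\E[W\psi(\bm X)]\ge\kappa/4$.
\end{theorem}

\subsection{Proof Roadmap}

Throughout this section, we fix a tree for which the conclusions of Theorem~\ref{thm:explore} hold. We use the tree to split $\1_K$ into pieces, and then compare each piece with its smoothing.

\paragraph{A Random Path.}
Consider a processed node with label $U$. Call $j$ \emph{found} at this node if it is open at $U$ and the direction $\bm u$ of some child satisfies $|\ip{\bm u}{\bm d_{U,j}}|\ge c$. Assign one such child to each found $j$. For $\bm x\in\R^n$, put
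\[
e_j(\bm x)=\exp\Bigl(\beta\Bigl(\ell-\frac{s_j(\bm x)}{\|\bm v_j\|_U}\Bigr)\Bigr),\qquad Z(\bm x)=1+\sum_{j\text{ found}}e_j(\bm x).
\]
The path of $\bm x$ starts at the root. At a processed node it \emph{stops} with probability $1/Z(\bm x)$. Otherwise it selects a found $j$, with probability $e_j(\bm x)/Z(\bm x)$, and moves to the assigned child. It \emph{fails} if it reaches level $R$.

Let $\omega$ range over the possible sequences of fewer than $R$ selected indices. There are at most $(2k)^R\le\delta^{-R}$ of them. Write $U_\omega$ for the label of the node that $\omega$ reaches, and $\pi_\omega(\bm x)$ for the probability that the path selects $\omega$ and then stops. These are smooth positive functions with $\sum_\omega\pi_\omega\le1$.

\begin{lemma}[Partition of Unity]\label{lem:path}
Let $K^\circ$ be the set from Theorem~\ref{thm:local}.
\begin{enumerate}[(i)]
\item If $|\ip{\bm v_j}{\bm x-\bm x'}|\le t\|\bm v_j\|_{U_\omega}$ for all $j$, then $|\log\pi_\omega(\bm x)-\log\pi_\omega(\bm x')|\le at$.
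\item For every $\bm x$, the probability that the path stops at a node where some found $j$ has $s_j(\bm x)\le\frac\ell2\|\bm v_j\|_U$ is at most $R\delta$.
\item For $\bm x\in K^\circ$, we have $\sum_\omega\pi_\omega(\bm x)\ge1-\delta$.
\end{enumerate}
\end{lemma}

\paragraph{The Shell.}
For a label $U$, define
\[
\Delta_U(\bm x)=\max_{j\in[k]}\frac{-s_j(\bm x)}{\|\bm v_j\|_U},\qquad S_U=\{\bm x:|\Delta_U(\bm x)|\le\tau\}.
\]
Note that $K=\{\Delta_U\le0\}$. The next lemma says that smoothing moves a point only slightly on the scale of $\Delta_U$.

\begin{lemma}[Stability of Pairs]\label{lem:pair}
Let $(\bm x,\bm x')$ be a $U$-pair, and let $\mathcal E$ be the event that $|\ip{\bm v_j}{\bm x-\bm x'}|\le\tau\|\bm v_j\|_U$ for all $j$. For every $\pi:\R^n\to[0,1]$,
\[
\E[\pi(\bm x)\1_{\mathcal E^c}]=\E[\pi(\bm x')\1_{\mathcal E^c}]\le\delta\,\E\pi+\kappa .
\]
\end{lemma}

Smoothing can therefore change the value of $\1_K$ essentially only in the shell. The last ingredient is that the shells carry little weight where the paths stop.

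\begin{lemma}[Weight of the Shell]\label{lem:shell}
We have
\[
\sum_\omega\E[G_{U_\omega}\,\pi_\omega\,\1_{S_{U_\omega}}]\le0.12\,\mu\,\E G+O((k+R)\delta).
\]
\end{lemma}

\subsection{Analysis of the Random Path}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
\emph{Part (i).}
The function $\pi_\omega$ is a product of at most $R$ factors of the form $e_j/Z$ or $1/Z$. Each factor is defined at a label $U\subseteq U_\omega$, for which $\|\bm v_j\|_U\ge\|\bm v_j\|_{U_\omega}$. So each $\log e_j$, and hence each $\log Z$, changes by at most $\beta t$. The total change is at most $2R\beta t=at$.

\emph{Part (ii).}
At such a node, the stopping probability is at most $1/e_j(\bm x)\le e^{-\beta\ell/2}=\delta$. A path visits at most $R$ processed nodes.

\emph{Part (iii).}
An index with $s_j(\bm x)>2\ell\|\bm v_j\|_U$ is selected with probability at most $e^{-\beta\ell}=\delta^2$. Thus, except with probability $kR\delta^2\le\delta$, every selected index satisfies
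\begin{equation}\label{eq:close}
s_j(\bm x)\le2\ell\|\bm v_j\|_U .
\end{equation}
We show that no path can take $R$ steps that satisfy \eqref{eq:close}.

Let $E$ be the subspace that Theorem~\ref{thm:local} gives for $\bm x$, so $\dim E\le q$. For a label $U$, consider the positive definite operator
\[
A_U=(P_EP_{U^\perp}P_E+\delta^2I)\big|_E .
\]
Its determinant lies in $[\delta^{2q},2^q]$.

Consider a step that selects $j$ and moves in direction $\bm u$. Since $j$ is open, $b:=\|\bm v_j\|_U=|P_{U^\perp}\bm v_j|>\delta$. Put $\bm w=P_E\bm v_j$. By Theorem~\ref{thm:local} and \eqref{eq:close},
\[
|\bm v_j-\bm w|\le\lambda s_j(\bm x)\le2\lambda\ell b=cb/2 .
\]
Also $|\ip{\bm u}{\bm v_j}|\ge cb$, because $\bm u\in U^\perp$. It follows that
\[
|\ip{\bm u}{\bm w}|\ge cb/2,\qquad \bm w^\top A_U\bm w\le(3b/2)^2+\delta^2\le13b^2/4 .
\]
With $\bar{\bm u}=P_E\bm u$, we have $A_{U+\R\bm u}=A_U-\bar{\bm u}\bar{\bm u}^\top$. By Cauchy--Schwarz,
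\[
\frac{\det A_{U+\R\bm u}}{\det A_U}=1-\bar{\bm u}^\top A_U^{-1}\bar{\bm u}\le1-\frac{\ip{\bm u}{\bm w}^2}{\bm w^\top A_U\bm w}\le1-\frac{c^2}{13}.
\]
After $R$ steps this would force $Rc^2/13\le q\log(2/\delta^2)<3qL$, which contradicts the choice of $R$.
\end{proof}

\subsection{Analysis of the Shell}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
The equality follows from symmetry. For the inequality, write
\[
\ip{\bm v_j}{\bm x'-\bm x}=\ip{(\Gamma_U-I)\bm v_j}{\bm x}+\ip{\Theta_U\bm v_j}{\bm z}.
\]
The two terms are independent centered Gaussians. Their standard deviations are at most $\sqrt2\sigma^2\|\bm v_j\|_U$ and $\sqrt2\sigma\|\bm v_j\|_U$.

By \eqref{eq:params}, the first term has magnitude at most $\sigma\|\bm v_j\|_U$ for all $j$, outside a set of $\bm x$ of measure $2ke^{-1/(4\sigma^2)}\le\kappa$. For any fixed $\bm x$, the second term has magnitude at most $2\sigma\sqrt{2L}\,\|\bm v_j\|_U$ for all $j$, except with probability $2k\delta^2\le\delta$. Since $\sigma+2\sigma\sqrt{2L}\le\tau$, the claim follows.
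\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shell}]
Fix $\omega$, and write $U=U_\omega$ and $\pi=\pi_\omega$. Let $V_j$ be the set of points at which $j$ is the smallest index attaining the maximum in $\Delta_U$. These sets partition $\R^n$. On $S_U\cap V_j$ we have $|s_j|\le\tau\|\bm v_j\|_U$. We distinguish three kinds of index.

\emph{Case I: $j$ is not open.}
Then $|s_j|\le\delta$ on $S_U\cap V_j$. The set $\bigcup_j\{|s_j|\le\delta\}$ does not depend on $\omega$ and has measure at most $k\delta$. As $G_U\le1$ and $\sum_\omega\pi_\omega\le1$, these indices contribute at most $k\delta$ over all $\omega$.

\emph{Case II: $j$ is found.}
Since $\tau\le\ell/2$, Lemma~\ref{lem:path}(ii) shows that these indices contribute at most $R\delta$ over all $\omega$.

\emph{Case III: $j$ is open but not found.}
By Theorem~\ref{thm:explore}(i), $\gamma(B_{U,j})<\kappa$. Put $\bm d=\bm d_{U,j}$. Moving from $\bm x$ to $\bm x+t\bm d$ with $t\ge0$ increases $-s_j/\|\bm v_j\|_U$ by exactly $t$. It changes every $-s_i/\|\bm v_i\|_U$ by at most $t$. Hence
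\begin{equation}\label{eq:prism}
(S_U\cap V_j)+t\bm d\subseteq V_j\cap\{|\Delta_U-t|\le\tau\}.
\end{equation}
The function $\varphi=G_U\pi\phi$ is smooth and tends to zero along every ray, so
\[
\varphi(\bm x)\le\int_0^\infty|\partial_{\bm d}\varphi(\bm x+t\bm d)|\,dt .
\]
Integrate this bound over $S_U\cap V_j$. By \eqref{eq:prism}, each point of $V_j$ is reached for a set of times $t$ of length at most $2\tau$. Therefore
\[
\int_{S_U\cap V_j}\varphi\le2\tau\int_{V_j}|\partial_{\bm d}\varphi| .
\]
The three factors of $\varphi$ satisfy
\begin{align*}
|\partial_{\bm d}G_U|&\le a(G_U+\delta)+\sigma^{-1}\1_{B_{U,j}} &&\text{by Lemma~\ref{lem:grad}},\\
|\partial_{\bm d}\pi|&\le a\pi &&\text{by Lemma~\ref{lem:path}(i)},\\
|\partial_{\bm d}\phi|&\le a\phi+|\ip{\bm d}{\bm x}|\,\1\{|\ip{\bm d}{\bm x}|>a\}\,\phi .
\end{align*}
The last term has integral at most $e^{-a^2/2}\le\kappa$. Thus
\[
\int_{V_j}|\partial_{\bm d}\varphi|\le3a\,\E[(G_U+\delta)\pi\1_{V_j}]+2\kappa/\sigma .
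\]
Since $6a\tau=0.06\mu$ and $\tau/\sigma=4\sqrt L$, the indices of Case III contribute at most
\[
0.06\,\mu\,\E[(G_U+\delta)\pi]+16k\sqrt L\,\kappa
\]
for this $\omega$.

\emph{Summing over the paths.}
On the event $\mathcal E$ of Lemma~\ref{lem:pair}, Lemma~\ref{lem:path}(i) gives $\pi(\bm x')\le e^{a\tau}\pi(\bm x)\le2\pi(\bm x)$. Hence
\[
\E[G_U\pi]=\E[G(\bm x)\pi(\bm x')]\le2\,\E[G\pi]+\delta\,\E\pi+\kappa .
\]
Now sum over $\omega$. We have $\sum_\omega\pi_\omega\le1$ and $\sum_\omega\kappa\le\delta^2$, and $k\sqrt L\,\delta\le1$. So Case III contributes at most $0.12\,\mu\,\E G+O(\delta)$ in total.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weak}}

By Theorem~\ref{thm:explore}(ii), it suffices to find a processed node with $\|F_U\|_1\ge\kappa$. Suppose there is none.

\emph{Splitting the polyhedron.}
Put $p_\omega=\pi_\omega\1_K$. By Theorem~\ref{thm:local} and Lemma~\ref{lem:path}(iii),
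\begin{equation}\label{eq:split}
|\E[F\1_K]|\le\sum_\omega|\E[Fp_\omega]|+2\delta .
\end{equation}

\emph{One piece.}
Fix $\omega$, drop it from the notation, and take a $U$-pair $(\bm x,\bm x')$. By our supposition,
\[
|\E[F(\bm x)p(\bm x')]|=|\E[F_Up]|\le\kappa .
\]
On the event $\mathcal E$ of Lemma~\ref{lem:pair}, Lemma~\ref{lem:path}(i) gives
\[
|\pi(\bm x)-\pi(\bm x')|\le(e^{\mu/100}-1)\pi(\bm x)\le0.02\,\mu\,\pi(\bm x).
\]
On the same event $|\Delta_U(\bm x)-\Delta_U(\bm x')|\le\tau$, so $\1_K(\bm x)\ne\1_K(\bm x')$ implies $\bm x'\in S_U$. Therefore
\[
|p(\bm x)-p(\bm x')|\le0.02\,\mu\,\pi(\bm x)+\pi(\bm x')\1_{S_U}(\bm x')+(\pi(\bm x)+\pi(\bm x'))\1_{\mathcal E^c}.
\]
Multiply by $G(\bm x)$, take expectations, and use $|F|\le G\le1$ and Lemma~\ref{lem:pair}. This gives
\[
|\E[Fp]|\le0.02\,\mu\,\E[G\pi]+\E[G_U\pi\1_{S_U}]+2\delta\,\E\pi+3\kappa .
\]

\emph{Putting it together.}
Substitute this bound into \eqref{eq:split} and apply Lemma~\ref{lem:shell}. We obtain
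\[
|\E[F\1_K]|\le0.14\,\mu\,\E G+O((k+R)\delta)\le\mu\,\E G+\eps/M .
\]
After multiplication by $M$, this contradicts the hypothesis of the theorem.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:boost}

We finish with the potential and weights of \cite{KK09}. Let $\Phi(t)=1-t$ for $t\le0$ and $\Phi(t)=e^{-t}$ for $t\ge0$. Then $\Phi\ge0$, and $-\Phi'(t)=\min\{1,e^{-t}\}$ is $1$-Lipschitz.

\begin{algo}[\textsc{LearnIntersection}]
Start with the function $H=0$. Repeat the following steps at most $\lceil128/\kappa^2\rceil+1$ times, with fresh samples:
\begin{enumerate}[1.]
\item Give each sample the weight $W=Y\min\{1,e^{-YH(\bm X)}\}$, and run \textsc{Explore} to obtain $\mathcal H$.
\item Add the functions $\pm1$ and $\pm\sign H$ to $\mathcal H$. Estimate $\E[W\psi(\bm X)]$ for all $\psi\in\mathcal H$ to within $\kappa/16$, with total failure probability $\kappa^3$.
\item If some estimate is at least $3\kappa/16$, replace $H$ by $H+(\kappa/8)\psi$ for that $\psi$. Otherwise leave the loop.
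\end{enumerate}
Return $h=\sign H$.
\end{algo}

Fix a polyhedron $K$ for which $\chi=2\cdot\1_K-1$ has $\err(\chi)\le\OPT+\eps$. By a union bound, with probability at least $0.99$, all estimates are accurate and the conclusion of Theorem~\ref{thm:weak} holds in every round in which its hypothesis does. We assume this event.

\emph{Termination.}
Each update uses a function $\psi$ with $\E[W\psi(\bm X)]\ge\kappa/8$. So it lowers $\E\,\Phi(YH(\bm X))$ by at least
\[
\frac\kappa8\cdot\frac\kappa8-\frac12\Bigl(\frac\kappa8\Bigr)^2=\frac{\kappa^2}{128}.
\]
The potential starts at $1$ and stays nonnegative. Hence the algorithm leaves the loop in Step 3.

\emph{Accuracy.}
In the last round, every $\psi\in\mathcal H$ has $\E[W\psi(\bm X)]<\kappa/4\le\eps$. Using the constant functions, the function $-h$ and Theorem~\ref{thm:weak}, we get
\[
|\E W|\le\eps,\qquad \E[Wh(\bm X)]\ge-\eps,\qquad |\E[W\1_K(\bm X)]|\le\mu\,\E|W|+\eps .
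\]
The weight has the sign of $Y$ and magnitude at most $1$. Therefore
\[
\E|W|-2\err(\chi)\le\E[W\chi(\bm X)]\le2\mu\,\E|W|+3\eps .
\]
On every mistake of $h$ we have $|W|=1$, so
\[
\E|W|-2\err(h)=\E[Wh(\bm X)]\ge-\eps .
\]
Combining the last two displays and using $\mu\le1/4$,
\[
\err(h)\le\frac{\err(\chi)+3\eps/2}{1-2\mu}+\frac\eps2\le(1+4\mu)\OPT+6\eps .
\]
Running the algorithm with $\mu/4$ and $\eps/6$ gives the error bound in the theorem.

\emph{Sample complexity and running time.}
There are $O(\kappa^{-2})=e^{O(RL)}$ rounds. The function $H$ is evaluated by replaying its updates in order, and each update needs at most one polynomial evaluation. By Theorem~\ref{thm:explore} and Hoeffding's inequality, the total cost is
\[
n^{O(RL/\sigma^2)}=n^{O(L^{37}/\mu^{10})}.
\]
Since $L=O(\log(kM/(\eps\mu)))$, this completes the proof.\qed

\section*{AI Methodology}
This paper was written by an AI system. Its proofs have not been refereed or formally verified.

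\end{document}
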